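\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lst}{\operatorname{list}}
\newcommand{\val}[1]{\mathsf{#1}}

\title{Undecidability of Coloring a Lattice with Forbidden Differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a finite set $S$ of integer vectors, we ask for a coloring of $\Z^2$ in which points whose difference lies in $S$ get distinct colors. We prove that the least number of colors needed, the chromatic number of a Cayley graph of $\Z^2$, cannot be computed from $S$. In fact, for every fixed $k\ge 10^7$, deciding whether $k$ colors suffice is co-RE-complete. For some $S$, no optimal coloring has a nonzero period, and none is computable. Dimension two is the least possible. Earlier work gave undecidability only from dimension three on, with an unbounded number of colors.

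In one dimension, where these are the integer distance graphs, the same problem is PSPACE-complete for differences in unary and EXPSPACE-complete for differences in binary. For circulant graphs it is NP-complete, again with $k$ fixed.

The proofs force every coloring to contain a rigid periodic background, and place an instance of Periodic 3SAT in its holes.
\end{abstract}

\section{Introduction}

Given a finite set $S=-S\subseteq\Z^d\setminus\{0\}$ of \defn{forbidden differences}, the \defn{Cayley graph} $G(S)$ has vertex set $\Z^d$ and joins $x$ to $y$ when $x-y\in S$. A \defn{$k$-coloring} assigns one of $k$ colors to each vertex so that adjacent vertices differ. It is \defn{optimal} if $k$ is the least possible value $\chi(G(S))$. We consider two basic questions about these graphs.

\begin{problem}[$d$D Coloring]\label{prob:color}
Given $S\subseteq \Z^d$ and $k$, does $G(S)$ have a $k$-coloring?
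\end{problem}
\begin{problem}[$d$D Periodicity]\label{prob:period}
Does every $G(S)$ have an optimal coloring that is invariant under $d$ independent translations?
\end{problem}

A positive answer to Problem~\ref{prob:period} makes Problem~\ref{prob:color} decidable: search in parallel for a periodic coloring and for a finite subgraph with no coloring. For $d=1$, these are the \defn{distance graphs} of Eggleton, Erd\H os, and Skilton \cite{EES85,EES90}, and the pigeonhole principle gives a positive answer.

For $d\ge3$, negative answers follow from recent results on tiling. Let $T\subseteq\Z^d$ be finite, and let $S=(T-T)\setminus\{0\}$. Then $G(S)$ is $|T|$-colorable exactly when $T$ tiles $\Z^d$ by translation. Indeed, a tiling $X+T$ gives the color classes $X+t$ for $t\in T$; conversely, each class of a $|T|$-coloring meets each clique $x-T$ exactly once. Greenfeld and Tao \cite{GT24} found a tile with no periodic tiling in high dimension, and one is now known in $\Z^3$ \cite{OAI26}. Demaine and Langerman \cite{DL26} proved that tiling $\Z^3$ by translates of one tile is undecidable.

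This route is closed in the plane, where every tile that tiles does so periodically \cite{Bha20}. To our knowledge, both problems were open for $d=2$, and no fixed $k$ was known to make Problem~\ref{prob:color} undecidable in any dimension. We settle both problems in the plane, with $k$ fixed. Table~\ref{tab:history} places the results in context.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
Dim. & Graphs & Colors & Result\\
\midrule
2D & periodic graphs & $3$ & undecidable \cite{Bur84,Fre98}\\
1D & periodic graphs & $3$ & PSPACE-complete \cite{Orl81}\\
\midrule
3D & $G(S)$ & input & undecidable (from \cite{DL26})\\
2D & $G(S)$, $S=(T-T)\setminus\{0\}$ & $|T|$ & decidable (from \cite{Bha20})\\
2D & $G(S)$ & fixed $k\ge10^7$ & \textbf{co-RE-complete} (Thm.~\ref{thm:main})\\
2D & $G(S)$ & fixed $4\le k<10^7$ & open\\
$d$D & $G(S)$ & $3$ & decidable (Prop.~\ref{prop:three})\\
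\midrule
1D & $G(S)$ & input & decidable \cite{EES90}\\
1D & $G(S)$, unary & fixed $k\ge10^7$ & \textbf{PSPACE-complete} (Thm.~\ref{thm:main})\\
1D & $G(S)$, binary & fixed $k\ge10^7$ & \textbf{EXPSPACE-complete} (Thm.~\ref{thm:main})\\
\midrule
finite & circulant & input & NP-complete \cite{CGV98}\\
finite & circulant & fixed $k\ge10^7$ & \textbf{NP-complete} (Cor.~\ref{cor:circulant})\\
\bottomrule
\end{tabular}
\caption{Coloring graphs with translational symmetry. New results are in bold.}
\label{tab:history}
\end{table}

\subsection{Our Results: Coloring the Plane}

For every fixed $k\ge10^7$, we prove the following (see Section~\ref{sec:hardness}).
\begin{enumerate}
\item Deciding whether $G(S)$ is $k$-colorable is co-RE-complete in every dimension $d\ge2$ (Theorem~\ref{thm:main}). In particular, the chromatic number is not computable.
\item Some $S\subseteq\Z^2$ has $\chi(G(S))=k$, yet no $k$-coloring of $G(S)$ is computable or has even one nonzero period (Corollary~\ref{cor:aperiodic}).
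\end{enumerate}
Compared with what follows from \cite{DL26}, this lowers the dimension to the optimal value $2$ and makes the number of colors a constant. Some lower bound on $k$ is necessary, because $3$-colorability is decidable (Proposition~\ref{prop:three}). We have not optimized the constant, and we do not settle the range $4\le k<10^7$. We also do not treat restricted families of sets $S$, such as the Voronoi vectors of a lattice \cite{DMMV21}.

\subsection{Our Results: Coloring the Line}

For the same values of $k$, the construction also works in one dimension.
\begin{enumerate}\setcounter{enumi}{2}
\item Deciding $k$-colorability of a distance graph is PSPACE-complete when $S$ is written in unary, and EXPSPACE-complete when $S$ is written in binary (Theorem~\ref{thm:main}).
\item The shortest period of an optimal coloring can be $2^{\Omega(\sqrt{\max S})}$ (Corollary~\ref{cor:period}). The pigeonhole upper bound is $k^{\max S}$.
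\item Deciding $k$-colorability of an explicitly given circulant graph is NP-complete (Corollary~\ref{cor:circulant}).
\end{enumerate}
The closest earlier hardness result we know is that of Codenotti, Gerace, and Vigna \cite{CGV98} for circulant graphs, in which the number of colors grows with the input.

\subsection{Our Results: Periodic Backgrounds}

Our plan comes from the MIT--ULB CompGeom Group \cite{MITULB25}. They carry Periodic 3SAT through a chain of local reductions to a tiling problem on a periodic region. They then turn the complement of that region into one more tile, whose copies can fit together in only one way \cite[Theorems 5.1 and 5.3]{MITULB25}. Thus a problem with no visible periodic input builds its own background, and the hard instance sits in the holes.

In a Cayley graph we cannot supply separate pieces for the background and for the instance. All colors obey the same rule, and all vertices look alike. Two constructions overcome this.
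\begin{enumerate}\setcounter{enumi}{5}
\item Periodic list coloring stays hard with $19$ protovertices and fixed lists, when edges may be long (Section~\ref{sec:reductions}). This is what keeps $k$ constant.
\item There is a Cayley graph in which every color class of every $k$-coloring is, modulo a lattice, a large square together with a few remote points (Section~\ref{sec:hardness}). The squares lock into a pattern with small holes. A hole can take only the colors whose remote points reach it, so the holes come with lists.
\end{enumerate}
The pattern of squares is a variant of the classical Pythagorean tiling. Placing objects at positions with distinct differences, so that one forbidden difference acts on one pair, is also a standard device; see, e.g., \cite{CGV98}.

\section{Periodic Graphs}

We use the terminology of \cite{MITULB25}. A \defn{$d$D periodic graph} is specified by a finite set $U$ of \defn{protovertices} and a finite set of \defn{protoedges} $(u,v,\delta)\in U\times U\times\Z^d$. Its vertex set is $U\times\Z^d$, and the protoedge $(u,v,\delta)$ joins $(u,z)$ to $(v,z+\delta)$ for every $z$. The graphs $G(S)$ are the loopless periodic graphs with a single protovertex.

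If each protovertex $u$ has a set $\lst(u)$ of colors, a \defn{list coloring} is a proper coloring $\psi$ with $\psi(u,z)\in\lst(u)$ for all $u$ and $z$.

Throughout, $\|\cdot\|$ is the maximum norm and $\mathbf e_1,\dots,\mathbf e_d$ are the unit vectors. The \defn{span} of a periodic instance is the largest norm of an offset $\delta$ appearing in it.

\section{Periodic Problems and Reductions}\label{sec:reductions}

This section moves all the information in a periodic formula into the offsets of a periodic graph with boundedly many protovertices.

\subsection{Periodic 3SAT}

An instance of \defn{Periodic 3SAT} has protovariables $x_1,\dots,x_a$, giving Boolean variables $x_v^z$ for $z\in\Z^d$. It also has $b$ protoclauses, each a disjunction of three literals of the form $x_v^\delta$ or $\neg x_v^\delta$; repeated literals are allowed. The copy of a protoclause at $z$ is obtained by adding $z$ to its superscripts. We ask whether one assignment satisfies all copies.

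\begin{theorem}[\cite{Orl81,Fre98,MHRS98}; see {\cite[Theorem 3.3 and Table 4]{MITULB25}}]\label{thm:sat}
Periodic 3SAT is co-RE-complete in 2D. In 1D, it is PSPACE-complete for span at most $1$, and EXPSPACE-complete for arbitrary offsets written in binary.
\end{theorem}

Appending zero coordinates to the offsets extends the 2D hardness to every $d\ge2$.

\subsection{Periodic Selection}

In \defn{Periodic Selection}, each point of $\Z^d$ selects one value on each of five \defn{tracks}:
\begin{gather*}
W\in\{\val W_0,\val W_1\},\qquad W'\in\{\val W'_0,\val W'_1\},\qquad M\in\{\val{low},\val{high},\val{mark}\},\\
V\in\{\val{blank},\val{true},\val{false}\},\qquad C\in\{\val{idle},\val C_1,\val C_2,\val C_3\}.
\end{gather*}
There are $14$ values in all. The input is a finite set of \defn{conflicts} $(\alpha,\beta,\delta)$, where $\alpha$ and $\beta$ are values of different tracks. A selection is \defn{valid} if, for every conflict, there is no $z$ with $\alpha$ selected at $z$ and $\beta$ selected at $z+\delta$.

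\begin{lemma}\label{lem:selection}
A Periodic 3SAT instance with $a$ protovariables, $b$ protoclauses, and span $\sigma$ reduces in polynomial time to a Periodic Selection instance of the same dimension and span at most $2ab(\sigma+1)$.
\end{lemma}

\begin{proof}
Put $P=2ab$ and $\tilde z=(Pz_1,z_2,\dots,z_d)$. We use four groups of conflicts.
\begin{enumerate}
\item \textbf{Wave.} For $t\in\{0,1\}$: the conflicts $(\val W_t,\val W'_{1-t},0)$ and $(\val W_t,\val W'_t,\frac P2\mathbf e_1)$, and $(\val W_t,\val W'_{1-t},\mathbf e_s)$ for $2\le s\le d$.
\item \textbf{Marker.} The conflicts $(\val{low},\val W_1,0)$ and $(\val{high},\val W_0,\mathbf e_1)$.
\item \textbf{Activation.} The conflicts $(\val{mark},\val{blank},v\mathbf e_1)$ for $1\le v\le a$, and $(\val{mark},\val{idle},-aj\mathbf e_1)$ for $1\le j\le b$.
\item \textbf{Literals.} If literal $i$ of protoclause $j$ is $x_v^\delta$, the conflict $(\val C_i,\val{false},(aj+v)\mathbf e_1+\tilde\delta)$. If it is $\neg x_v^\delta$, the same with $\val{true}$ in place of $\val{false}$.
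\end{enumerate}

Consider a valid selection. By the first group, $W$ depends only on the first coordinate and flips when that coordinate increases by $P/2$. After a translation, $W(0)=\val W_1$ and $W(\mathbf e_1)=\val W_0$. The second group then forces $M(\tilde z)=\val{mark}$ for every $z$. By the third group, $V(\tilde z+v\mathbf e_1)$ is a truth value, which we assign to $x_v^z$. Likewise $C(\tilde z-aj\mathbf e_1)=\val C_i$ for some $i$. By the fourth group, literal $i$ of the copy of protoclause $j$ at $z$ is true.

Conversely, take a satisfying assignment. Let $W$ and $W'$ have subscript $1$ at $y$ exactly when $y_1$ is congruent modulo $P$ to a number in $(-P/2,0]$. Put $M(y)=\val{mark}$ when $P\mid y_1$. Elsewhere use $\val{low}$ if $W(y)=\val W_0$ and $\val{high}$ otherwise. Let $V(\tilde z+v\mathbf e_1)$ be the value of $x_v^z$, and let $C(\tilde z-aj\mathbf e_1)$ name a true literal of the copy of protoclause $j$ at $z$. Everywhere else, use $\val{blank}$ and $\val{idle}$.

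The first three groups are respected. Suppose a conflict of the fourth group, created for $(j,v)$, leads from the position of a protoclause $j'$ to the position of a protovariable $v'$. Then $a(j-j')\equiv v'-v\pmod P$. The two sides differ by less than $ab$, so they are equal. As $|v'-v|<a$, we get $j=j'$ and $v=v'$. So the conflict compares a literal only with its own variable, and it is respected because the selected literal is true.
\end{proof}

\subsection{Periodic List Coloring}

\begin{lemma}\label{lem:list}
There are fixed lists $\lst(1),\dots,\lst(19)\subseteq\{0,\dots,14\}$ with the following property. Periodic Selection reduces in polynomial time, with the same dimension and span, to list coloring of a periodic graph on protovertices $1,\dots,19$ in which every protoedge joins two different protovertices.
\end{lemma}

\begin{proof}
The colors are the $14$ values and one more color $\top$. Each of the five tracks $X$ is a protovertex whose list is the set of values of $X$. Each value $\alpha$ of $X$ gives a protovertex $[\alpha]$ with list $\{\alpha,\top\}$ and a protoedge $(X,[\alpha],0)$. Each conflict $(\alpha,\beta,\delta)$ gives the protoedge $([\alpha],[\beta],\delta)$.

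In a list coloring, $[\alpha]$ has color $\top$ wherever its track has color $\alpha$. So the tracks form a valid selection. Conversely, given a valid selection, color $[\alpha]$ with $\top$ where $\alpha$ is selected and with $\alpha$ elsewhere. This coloring is proper, because $\top$ is the only color that the two ends of a conflict edge can share.
\end{proof}

\section{Coloring Algorithms}

The results in this section are not new. We include them to show that the hardness results are tight.

\subsection{Any Number of Colors}

\begin{lemma}\label{lem:upper}
Fix $k$.
\begin{enumerate}
\item[(a)] In every dimension, $k$-colorability of $G(S)$ is in co-RE.
\item[(b)] In 1D, with $D=\max S$, it is decidable in space polynomial in $D$. If there is a $k$-coloring, there is one of period at most $k^D$.
\item[(c)] In 2D, if some $k$-coloring has a nonzero period, then some $k$-coloring has two independent periods.
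\end{enumerate}
\end{lemma}

\begin{proof}
By compactness, $G(S)$ is $k$-colorable if and only if every finite box is. This gives (a).

For (b), form a directed graph whose vertices are the colorings of $D$ consecutive integers and whose arcs are the proper colorings of $D+1$ consecutive integers. Colorings of $G(S)$ are its two-way infinite walks. One exists exactly when there is a cycle, and a shortest cycle has length at most $k^D$. We can guess a cycle in space $O(D)$, and Savitch's theorem removes the nondeterminism.

For (c), a coloring with period $w\ne0$ is a coloring of $\Z^2/\Z w$. This group is $\Z$ times a finite group, so the cycle argument from (b) supplies a second period.
\end{proof}

\subsection{Three Colors}

The next proof uses winding numbers of maps to a triangle. We recall this method, applied to abelian Cayley graphs, from work of Krebs and Sankar and of Alweiss, and we claim no credit for the criterion.

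\begin{proposition}\label{prop:three}
$G(S)$ is $3$-colorable if and only if some $\theta\in[0,1]^d$ has $\langle\theta,s\rangle\in[\frac13,\frac23]+\Z$ for all $s\in S$. Hence $3$-colorability is decidable in every dimension.
\end{proposition}

\begin{proof}
Given $\theta$, color $x$ by $\lfloor3\langle\theta,x\rangle\rfloor\bmod3$.

Conversely, let $f$ be a coloring by $\Z_3$. For $s\in S$, let $\omega(x,s)\in\{\pm1\}$ be congruent to $f(x+s)-f(x)$. The sum $\Omega$ of $\omega$ along a closed walk of length $t$ satisfies $\Omega\equiv0\pmod3$ and $\Omega\equiv t\pmod2$. For $t=4$, this forces $\Omega=0$. A closed walk and its translate by an element of $S$ are joined by a ladder of closed $4$-walks, so they have the same $\Omega$.

Let $m_s\in[-1,1]$ be the limit of the averages of $\omega(\cdot,s)$ over growing boxes of the group $\langle S\rangle$, along a subsequence on which all these limits exist. If $s_1+\dots+s_t=0$, then averaging the translates of this closed walk gives $\sum_i m_{s_i}=\Omega$. Therefore
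\[
\sum_i\Bigl(\frac12+\frac{m_{s_i}}6\Bigr)=\frac{3t+\Omega}6\in\Z .
\]
So $s\mapsto\frac12+\frac{m_s}6$ extends to a homomorphism $\langle S\rangle\to\mathbb R/\Z$. As $\mathbb R/\Z$ is divisible, it extends further to $\Z^d$, which gives $\theta$. The condition on $\theta$ is a finite disjunction of linear programs.
\end{proof}

\section{Coloring Hardness}\label{sec:hardness}

Fix $k\ge10^7$ and the lists of Lemma~\ref{lem:list}. We first build a Cayley graph $H$ of a finite cyclic group whose $k$-colorings are rigid. Then we lift $H$ to $\Z^d$ and add the edges of the instance. We describe the cyclic group as a quotient of an auxiliary plane $\Z^2$, whatever the value of $d$.

\subsection{Square + Remote Points}

By Bertrand's postulate, there are two primes in $(k/100,k/25]$. Both exceed $\sqrt k$, so one of them does not divide $k$. Call it $\mu$; note that $\mu>10^5$.

Let $\ell=2r+1$ be an odd multiple of all odd primes dividing $k$. Below, $O(1)$ denotes a quantity bounded in terms of $k$ alone. We take $\ell$ large enough, in terms of $k$, for each of the finitely many comparisons with such quantities. Define
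\begin{gather*}
p=(\ell,1),\qquad q=(-38,\ell),\qquad L=\Z p+\Z q,\\
K=\{ip+jq:\mu i+j\equiv0\pmod k\},\qquad \Gamma=\Z^2/K .
\end{gather*}
The subgroup $L/K$ is cyclic of order $k$, generated by $q$. We use the same symbol for a point of $\Z^2$ and its image in $\Gamma$.

Let $Q=[-r,r]^2\cap\Z^2$, and write $tQ=[-tr,tr]^2\cap\Z^2$. The squares $Q+L$ are disjoint and leave holes of size $38\times1$; see Figure~\ref{fig:squares}. For $1\le u\le19$, put
\[
\eta_u=(r+1-u,\;r+1),\qquad g_u=\eta_u+3p+45u^2q .
\]
The \defn{remote points} are the points $\pm(g_u+3iq)$ with $i\in\lst(u)$. Let $E^+$ consist of those with sign $+$, and set
\[
E=E^+\cup(-E^+),\qquad A=Q\cup E,\qquad F=E+E,\qquad N=A-A=2Q\cup(E+Q)\cup F .
\]
Both $|E|$ and $|F|$ are $O(1)$. Let $H$ be the graph on $\Gamma$ that joins $x$ and $y$ when $x-y$ is not in the image of $N$. Every translate of $A$ is independent in $H$.

\begin{figure}[ht]
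\centering
\begin{tikzpicture}[scale=0.17]
\foreach \i in {0,...,3}{\foreach \j in {0,1,2}{
  \draw[fill=gray!20] ({7*\i-2*\j},{\i+7*\j}) rectangle ++(7,7);}}
\foreach \i in {0,1,2}{\foreach \j in {0,1}{
  \fill ({7*\i-2*\j+5},{\i+7*\j+7}) rectangle ++(2,1);}}
\end{tikzpicture}
\caption{The squares $Q+L$ (gray) and their holes (black), drawn with side $7$ and holes of width $2$. Each square will have one color. Each hole point takes its color from a remote square.}
\label{fig:squares}
\end{figure}

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}
\item[(a)] $\Gamma$ is cyclic of order $n=k(\ell^2+38)$. The elements $(1,0)$ and $(0,1)$ have order at least $\ell^2/38$. Nonzero vectors of $L$ have norm at least $\ell-38$.
\item[(b)] Each element of $\Gamma$ is uniquely $w+jq$ with $w\in Q\cup\{\pm g_1,\dots,\pm g_{19}\}$ and $j\in\Z_k$.
\item[(c)] The box $B=[-7.25\ell,7.25\ell]\times[-33000\ell,33000\ell]$ contains $A$, $N$, and all $g_v-g_u$. If $x,y,z\in B\cap\Z^2$ and $x-y\equiv z\pmod K$, then $x-y=z$.
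\item[(d)] In $\Z^2$, for distinct $e,e'\in E$,
\[
N\cap4Q=2Q,\qquad N\cap(e+3Q)=e+Q,\qquad N\cap(e-e'+2Q)\subseteq F .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The map $(x,y)\mapsto x-\ell y\bmod(\ell^2+38)$ has kernel $L$. This gives the order of $\Gamma$ and the bounds on the two element orders. The norm bound follows from $ip+jq=(i\ell-38j,\,i+j\ell)$. The lattice $K$ has basis $kq=(-38k,k\ell)$ and $p-\mu q=(\ell+38\mu,\,1-\mu\ell)$. An odd prime dividing $k\ell$ divides $\ell$, so it does not divide $1-\mu\ell$. Also $\ell+38\mu$ is odd. So the four entries have no common factor, and $\Gamma$ is cyclic. This proves (a).

Put $R=(\ell^2-1)/2$. The expression $x-\ell y$ maps $Q$ bijectively to $[-R,R]\cap\Z$, and it maps $\pm\eta_u$ to $\mp(R+u)$. So $Q\cup\{\pm\eta_u\}$ contains one point of each coset of $L$. As $g_u\equiv\eta_u\pmod L$, this proves (b).

For the rest, note that
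\begin{equation}\label{eq:position}
g_u+3iq=\ell\cdot\bigl(\tfrac72,\ \tfrac12+45u^2+3i\bigr)+O(1),\qquad 45u^2+3i\le16287 .
\end{equation}
This gives the containments in (c). If $x-y-z=ip+jq$, then $|i|\le21$ and $|j|\le99000<\mu$. Hence $|\mu i+j|<22\mu<k$. So $\mu i+j\equiv0\pmod k$ forces $\mu i+j=0$, and then $i=j=0$.

By \eqref{eq:position}, distinct remote points are at distance at least $3\ell-O(1)>4r$. A sum of three remote points has first coordinate of absolute value at least $\frac72\ell-O(1)>5r$. In particular, each remote point has norm greater than $5r$. Comparing the three parts $2Q$, $E+Q$, and $F$ of $N$ with the sets in (d), and using $E=-E$, gives (d).
\end{proof}

\subsection{Large Independent Sets}

The remote points add whole squares $e+Q$ of allowed differences. An independent set could use these to split into two distant parts. The next lemma shows that splitting loses too much area. This is why we use squares: an interval could be split at no cost.

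\begin{lemma}\label{lem:independent}
There is $C_0=O(1)$ such that every independent set of $H$ has at most $\ell^2+C_0$ points. Every independent set with at least $\ell^2-kC_0$ points lies in a translate of $A$.
\end{lemma}

\begin{proof}
Let $I$ be a nonempty independent set, translated so that $0\in I$. Represent each of its points by a point of $N$. By Lemma~\ref{lem:basic}(c), we then have $I-I\subseteq N$ in $\Z^2$. We work in $\Z^2$ and use Lemma~\ref{lem:basic}(d) throughout.

Put $I_0=I\cap2Q$ and $I_e=I\cap(e+Q)$ for $e\in E$. For $e\ne e'$ we have $I_e-I_{e'}\subseteq F$. So if $|I_e|>|F|$, then every other $I_{e'}$ is empty. Choosing $e$ to maximize $|I_e|$, we obtain
\[
|I|\le|I_0|+|I_e|+O(1).
\]
As $I_0-I_0\subseteq N\cap4Q=2Q$, the set $I_0$ lies in a translate of $Q$. So does $I_e$.

Suppose both sets have at least two points. We have $I_e-I_0\subseteq N\cap(e+3Q)=e+Q$. So the widths of their bounding boxes, counted in lattice points, add up to at most $\ell+1$, and so do the heights. Enlarge the boxes to sizes $(r+1+s)\times(r+1+t)$ and $(r+1-s)\times(r+1-t)$, where $|s|,|t|\le r$. Neither box is $1\times1$, so $st\le r(r-1)$. Therefore
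\[
|I_0|+|I_e|\le2(r+1)^2+2st\le\ell^2-\ell+2 .
\]
If instead one set has at most one point, then $|I_0|+|I_e|\le\ell^2+1$. This proves the first claim.

Now let $|I|\ge\ell^2-kC_0$. The first case is impossible, so one of $I_0,I_e$ has $\ell^2-O(1)$ points. Call it $J$, and translate $I$ so that $J\subseteq Q$. As $|J|>\ell^2-\ell$, the set $J$ meets all four sides of $Q$.

Take any $x\in I$. Since $|J|>|F|$, some $y\in J$ has $x-y\in2Q\cup(E+Q)$. If $x-y\in2Q$, then $x-J\subseteq N\cap4Q=2Q$, and the four sides force $x\in Q$. If $x-y\in e'+Q$ with $e'\in E$, then $x-J\subseteq N\cap(e'+3Q)=e'+Q$, and the four sides force $x=e'$. Thus $I\subseteq A$.
\end{proof}

\subsection{Locking the Squares}

Consider a $k$-coloring of $H$. Since $n\ge k\ell^2$, Lemma~\ref{lem:independent} shows that every color class has at least $\ell^2-kC_0$ points. Thus class $j$ lies in $t_j+A$ for some $t_j\in\Gamma$, and it contains all but $O(1)$ points of the square $t_j+Q$. We call $t_j$ its \defn{center}.

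By Lemma~\ref{lem:basic}(c), two different translates of $Q$ in $\Gamma$ share at most $\ell^2-\ell$ points. So the centers are unique. For the same reason,
\begin{equation}\label{eq:stable}
\text{two $k$-colorings of $H$ that differ at one vertex give each color the same center.}
\end{equation}

\begin{lemma}\label{lem:neighbor}
For every center $t$, there are centers $t+(\ell,\varepsilon)$ and $t+(\varepsilon',\ell)$ with $\varepsilon,\varepsilon'=O(1)$.
\end{lemma}

\begin{proof}
We prove the first statement; exchanging the coordinates proves the second. Let $\varphi(x)$ count the squares $t_j+Q$ that contain $x$. Only remote points can cover a point with $\varphi(x)=0$, so there are at most $k|E|$ such points. Since $\sum_x\varphi(x)=k\ell^2\le n$, at most $2k|E|$ points have $\varphi(x)\ne1$.

Let $x_0=t+(\ell,0)$. For $y\in\Z$, define
\[
\nu(y)=\#\{j:t_j=x_0+(0,y)\}-\#\{j:t_j+(\ell,0)=x_0+(0,y)\},\qquad
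\Delta(y)=\sum_{y'=y-r}^{y+r}\nu(y').
\]
A step to the right enters squares through their left sides and leaves them through their right sides. Hence
\[
\Delta(y)=\varphi\bigl(x_0+(-r,y)\bigr)-\varphi\bigl(x_0+(-r-1,y)\bigr).
\]
By Lemma~\ref{lem:basic}(a), the points $x_0+(0,y)$ with $-(2k+2)\ell\le y\le\ell$ are distinct in $\Gamma$. In this range, $\nu$ therefore has at most $2k$ nonzero values, and $\Delta$ has at most $4k|E|$.

Put $c=4k|E|+1$, and suppose that no center has the form $x_0+(0,y)$ with $|y|\le c$. Then $\nu\le0$ on $[-c,c]$, and $\nu(0)<0$. Choose $m\in\{1,\dots,2k+1\}$ so that $\nu$ vanishes on $[-m\ell-c,-m\ell+c]$. For $|y|\le c$, let
\[
\Sigma(y)=\sum_{y-m\ell<y'\le y}\nu(y')=\sum_{s=0}^{m-1}\Delta(y-r-s\ell).
\]
For $1\le y\le c$, we have $\Sigma(y)-\Sigma(-y)=\sum_{-y<y'\le y}\nu(y')<0$. So at least $c$ of the sums $\Sigma(y)$ are nonzero. Different sums involve different arguments of $\Delta$, all in the range above. Thus $\Delta$ has at least $c$ nonzero values there, a contradiction.
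\end{proof}

\begin{lemma}\label{lem:lock}
The $k$ centers form a coset of $L/K$.
\end{lemma}

\begin{proof}
Translate so that $0$ is a center. Applying the second statement of Lemma~\ref{lem:neighbor} repeatedly gives centers
\[
\tau_s=sq+(\xi_s,0)\qquad(0\le s<k),\qquad \xi_0=0,\quad\xi_s=O(1).
\]
The only vector of $L$ with norm $O(1)$ is zero, and $q$ has order $k$ in $\Gamma$. So the $\tau_s$ are distinct, and they are all the centers.

By the first statement of Lemma~\ref{lem:neighbor}, each $s$ has an $s'$ with $\tau_{s'}=\tau_s+(\ell,\varepsilon)$ and $\varepsilon=O(1)$. This says that
\[
(s'-s)q-p+(\xi_{s'}-\xi_s,\ 1-\varepsilon)\in K .
\]
The last summand lies in $L$ and has norm $O(1)$, so it is zero. Then $(s'-s)q-p\in K$, which means $s'\equiv s+\mu\pmod k$. Thus $\xi_{s+\mu}=\xi_s$ for all $s\in\Z_k$. Since $\mu$ is coprime to $k$, every $\xi_s$ is zero.
\end{proof}

\subsection{Lifting the Background}

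Fix $d\ge1$, and identify $\Gamma$ with $\Z_n$. Define $\pi:\Z^d\to\Gamma$ by $\pi(x)=x_1\bmod n$. The map $\iota(z)=(nz_1,z_2,\dots,z_d)$ is an isomorphism from $\Z^d$ to $\ker\pi$. The \defn{background differences} are
\[
S_0=\{s\in\Z^d:\ \|s\|\le n\text{ and }\pi(s)\text{ is not in the image of }N\}.
\]
Call a map $f:\Z^d\to\Z_k$ \defn{aligned} if $\pi(x)\in A+f(x)q$ for every $x$.

\begin{lemma}\label{lem:lift}
Every aligned map is a $k$-coloring of $G(S_0)$. Conversely, every $k$-coloring of $G(S_0)$ uses all $k$ colors, and becomes aligned after a translation and a renaming of the colors.
\end{lemma}

\begin{proof}
If an aligned map has $f(x)=f(y)$, then $\pi(x-y)\in A-A=N$. So $x-y\notin S_0$.

Now let $f$ be a $k$-coloring. A \defn{window} is a translate of $\{0,\dots,n\}^d$. A \defn{sample} is a subset of a window that $\pi$ maps bijectively to $\Gamma$. The restriction of $f$ to a sample is a $k$-coloring of $H$. So it uses every color and assigns a center to each.

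Any two samples in one window are connected by replacing one point at a time. By \eqref{eq:stable}, they assign the same centers. Two windows that differ by a unit vector contain a common sample, namely $n$ consecutive points in direction $\mathbf e_1$. Hence all samples in $\Z^d$ assign the same centers.

By Lemma~\ref{lem:lock}, we can translate and rename the colors so that color $j$ has center $jq$. Every point belongs to some sample, so $f$ is aligned.
\end{proof}

\subsection{Filling the Holes}

\begin{theorem}\label{thm:reduction}
Let $\mathcal G$ be a $d$D periodic graph of span $\sigma$ as in Lemma~\ref{lem:list}. For fixed $k\ge10^7$ and fixed $d$, we can compute in polynomial time a set $S\supseteq S_0$ of vectors of norm at most $n(\sigma+1)$ such that $G(S)$ is $k$-colorable if and only if $\mathcal G$ has a list coloring.
\end{theorem}

\begin{proof}
For $\gamma\in\Gamma$, let $\widehat\gamma$ be its preimage in $\{0,\dots,n-1\}\mathbf e_1$. Form $S$ by adding to $S_0$ the two vectors
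\[
\pm\bigl(\widehat{g_v}-\widehat{g_u}+\iota(\delta)\bigr)
\]
for each protoedge $(u,v,\delta)$. Since $u\ne v$, their images under $\pi$ are nonzero.

\textbf{From a $k$-coloring to a list coloring.} By Lemma~\ref{lem:lift}, we may assume that the $k$-coloring $f$ is aligned. The points of $A$ congruent to $g_u$ modulo $L$ are the points $g_u+3iq$ with $i\in\lst(u)$. Therefore
\[
f\bigl(\widehat{g_u}+\iota(z)\bigr)=-3\psi(u,z)\quad\text{in }\Z_k
\]
for a unique $\psi(u,z)\in\lst(u)$. The added differences make $\psi$ proper.

\textbf{From a list coloring to a $k$-coloring.} Given $\psi$, we place $k$ copies of it and $k$ reflected copies in the holes. For $j\in\Z_k$, set $f=j$ on $\pi^{-1}(Q+jq)$, and set
\begin{align*}
f\bigl(\widehat{jq}+\widehat{g_u}+\iota(z)\bigr)&=j-3\psi(u,z),\\
f\bigl(\widehat{jq}-\widehat{g_u}-\iota(z)\bigr)&=j+3\psi(u,z).
\end{align*}
By Lemma~\ref{lem:basic}(b), this defines $f$ exactly once at every point. The map $f$ is aligned, because $jq\pm g_u=\pm(g_u+3iq)+(j\mp3i)q$. So it respects $S_0$.

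It remains to check $s=\widehat{g_v}-\widehat{g_u}+\iota(\delta)$ for a protoedge $(u,v,\delta)$. Suppose that $f(x)=f(x+s)$. Then
\[
\pi(x)=w+f(x)q\quad\text{and}\quad\pi(x+s)=w'+f(x)q\qquad\text{for some }w,w'\in A .
\]
By Lemma~\ref{lem:basic}(c), $w'-w=g_v-g_u$ holds in $\Z^2$. This vector has first coordinate $O(1)$, and its second coordinate has absolute value at least $135\ell$. By \eqref{eq:position}, the points $w,w'$ therefore lie both in $E^+$ or both in $-E^+$.

Suppose first that $w=g_{u'}+3iq$ and $w'=g_{v'}+3i'q$. Comparing second coordinates, and then first coordinates, gives
\[
15(v'^2-u'^2)+(i'-i)=15(v^2-u^2)\qquad\text{and}\qquad v'-u'=v-u .
\]
As $|i'-i|<15$ and $u\ne v$, we obtain $i'=i$ and $v'+u'=v+u$. Hence $u'=u$ and $v'=v$. So for some $j$ and $z$,
\[
x=\widehat{jq}+\widehat{g_u}+\iota(z),\qquad x+s=\widehat{jq}+\widehat{g_v}+\iota(z+\delta).
\]
Equality of their colors gives $\psi(u,z)=\psi(v,z+\delta)$, a contradiction.

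If $w,w'\in-E^+$, the same calculation applied to the pair $(-w',-w)$ shows that $w=-g_v-3iq$ for some $i$. So for some $j$ and $z$,
\[
x=\widehat{jq}-\widehat{g_v}-\iota(z),\qquad x+s=\widehat{jq}-\widehat{g_u}-\iota(z-\delta).
\]
Now $\psi(v,z)=\psi(u,z-\delta)$, again a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
Fix $k\ge10^7$. Deciding whether $G(S)$ is $k$-colorable is co-RE-complete, and thus undecidable, in every dimension $d\ge2$. In 1D, it is PSPACE-complete for $S$ in unary and EXPSPACE-complete for $S$ in binary. The hardness holds on instances with $\chi(G(S))\ge k$.
\end{theorem}

\begin{proof}
Membership is Lemma~\ref{lem:upper}. For hardness, compose Theorem~\ref{thm:sat}, Lemmas~\ref{lem:selection} and~\ref{lem:list}, and Theorem~\ref{thm:reduction}. The number $n$ and the set $S_0$ depend only on $k$ and $d$. A formula with $a$ protovariables, $b$ protoclauses, and span $\sigma$ yields differences of norm $O(ab(\sigma+1))$. For $\sigma\le1$, these can be written in unary in polynomial time. Finally, $S\supseteq S_0$ gives $\chi(G(S))\ge k$ by Lemma~\ref{lem:lift}.
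\end{proof}

\subsection{Aperiodic and Periodic Colorings}

The reductions also transfer solutions. After fixing one translation and one renaming of the colors, we read $x_v^z$ from the color of a single point. That point is $(nPz_1,z_2,\dots,z_d)$ plus a vector independent of $z$, where $P=2ab$.

\begin{corollary}\label{cor:aperiodic}
For every $k\ge10^7$, some $S\subseteq\Z^2$ has $\chi(G(S))=k$, while no $k$-coloring of $G(S)$ is computable or has a nonzero period.
\end{corollary}

\begin{proof}
Myers \cite{Mye74} constructed a finite set of Wang tiles that tiles the plane but has no computable tiling. The reduction of \cite[Theorems 3.2 and 3.3]{MITULB25} turns it into a satisfiable Periodic 3SAT instance. Every satisfying assignment computes a tiling: at each position, take the first tile whose variable is true. Apply our reductions to this instance. Then $\chi(G(S))=k$, and a computable $k$-coloring would give a computable tiling. A $k$-coloring with a nonzero period would give a doubly periodic one by Lemma~\ref{lem:upper}(c), and a doubly periodic coloring is computable.
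\end{proof}

\begin{corollary}\label{cor:period}
For every fixed $k\ge10^7$, there are sets $S\subseteq\Z$ with arbitrarily large maximum such that $\chi(G(S))=k$ and every periodic $k$-coloring has period $2^{\Omega(\sqrt{\max S})}$.
\end{corollary}

\begin{proof}
Describe an $m$-bit counter that increases by one modulo $2^m$ at every step. With one protovariable for each bit and each carry, this is a satisfiable 1D instance of span $1$ with $O(m)$ protovariables and protoclauses. It yields a set with $\max S=O(m^2)$. A coloring of period $T$ decodes to a satisfying assignment of period $T$, so $2^m$ divides $T$. By Lemma~\ref{lem:upper}(b), $\max S$ is unbounded as $m$ grows.
\end{proof}

\begin{corollary}\label{cor:circulant}
For every fixed $k\ge10^7$, deciding $k$-colorability of a circulant graph, given by its adjacency matrix, is NP-complete.
\end{corollary}

\begin{proof}
Membership is clear. View an ordinary 3SAT formula as a 1D periodic instance with all offsets zero, and construct $S$. Output the Cayley graph of $\Z_{nP}$ whose differences are $S\bmod nP$. It has polynomial size, and it has no loops because $\pi$ is nonzero on $S$.

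If the formula is satisfiable, use the same assignment at every position. The resulting selection and list coloring have period $P$. The resulting $k$-coloring of $\Z$ then has period $nP$, so it colors the circulant graph. Conversely, a $k$-coloring of the circulant graph pulls back to a $k$-coloring of $G(S)$, so the formula is satisfiable.
\end{proof}

\end{document}
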